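\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\plov}{plov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\dv}{div}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\N}{\mathsf{N}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cE}{\mathcal{E}}
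\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\title[Polynomial volume growth is a sum of squares]{The polynomial volume growth of a zero-entropy automorphism is a sum of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a complex torus, the polynomial volume growth of a zero-entropy automorphism is the sum of the squares of the sizes of its Jordan blocks. Lin, Oguiso and Zhang asked whether any other value can occur. We show that none does, for all projective varieties in characteristic zero: if $f$ is a zero-entropy automorphism of a projective $d$-fold, then
\[
\plov(f)=k_1^2+\dots+k_p^2
\]
for a partition $d=k_1+\dots+k_p$ attached to $f$. This determines the Gelfand--Kirillov dimensions of the associated twisted homogeneous coordinate rings.

The main step concerns semilinear automorphisms, such as discrete Painlev\'e equations. We prove that a primitive one of zero entropy, on a variety of irregularity zero, has at most quadratic degree growth in every dimension. The proof combines a jet determinant, a Tur\'an estimate, and the recently established existence of minimal models.
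\end{abstract}

\maketitle

\section{Introduction}

The growth of an automorphism of an abelian variety can be read from a single matrix, its differential at the origin. A general variety has no such matrix. Nevertheless, the known values of the polynomial volume growth are exactly those that a matrix would produce. This was proved to be the general rule only up to dimension four \cite{AVdB90,LOZ25,HJ26a}. We prove it in all dimensions in characteristic zero.

We work over $\bC$. The results on volume growth extend to any algebraically closed field of characteristic zero by the Lefschetz principle. Let $X$ be a projective variety of dimension $d$ and let $H$ be an ample divisor. An automorphism $f$ of $X$ has \emph{zero entropy} if $f^*$ is quasi-unipotent on the N\'eron--Severi space $\N^1(X)_\bR$. Put
\[
L_n\coloneqq\frac1n\sum_{t=0}^{n-1}(f^t)^*H,
\qquad
\plov(f)\coloneqq\limsup_{n\to\infty}\frac{\log\,(nL_n)^d}{\log n}.
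\]
The \emph{polynomial volume growth} $\plov(f)$ was introduced by Cantat and Paris-Romaskevich \cite{CPR21}.

\subsection{The values of the polynomial volume growth}

We first refine $\plov(f)$. By Lemma~\ref{lem:levels}, there are integers $\ell_1\ge\dots\ge\ell_d=0$ with
\begin{equation}\label{eq:levels}
L_n^a\cdot H^{d-a}\asymp n^{2(\ell_1+\dots+\ell_a)}\qquad(0\le a\le d).
\end{equation}

\begin{definition}[Levels]
The $\ell_a$ are the \emph{levels} of $f$. We write $r_j=r_j(X)$ for the number of levels equal to $j$.
\end{definition}

\begin{theorem}[Sum of squares]\label{thm:main}
Let $f$ be a zero-entropy automorphism of a projective variety of dimension $d\ge1$. Then
\[
r_0\ge r_1\ge r_2\ge\cdots.
\]
If $k_1\ge\dots\ge k_p$ is the partition of $d$ conjugate to $(r_0,r_1,\dots)$, then
\[
\plov(f)=k_1^2+\dots+k_p^2,
\qquad
(f^n)^*H\cdot H^{d-1}\asymp n^{2k_1-2}.
\]
\end{theorem}

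\begin{corollary}\label{cor:values}
Fix $d\ge1$.
\begin{enumerate}
\item The values of $\plov$ on zero-entropy automorphisms of projective $d$-folds are exactly the sums $\sum k_i^2$ over the partitions of $d$. Each is attained on $E^d$, for any elliptic curve $E$.
\item The Gelfand--Kirillov dimensions of the twisted homogeneous coordinate rings $B(X,f,L)$, with $X$ smooth projective of dimension $d$, $f$ of zero entropy and $L$ ample, are exactly the numbers $1+\sum k_i^2$.
\item Suppose that $(f^n)^*H\cdot H^{d-1}\asymp n^{2\kappa-2}$, and write $d=a\kappa+b$ with $0\le b<\kappa$. Then $\plov(f)\le a\kappa^2+b^2$, and this is sharp for all $1\le\kappa\le d$.
\end{enumerate}
\end{corollary}

For example, the values are $5,7,9,11,13,17,25$ in dimension five and $6,8,10,12,14,18,20,26,36$ in dimension six.

\begin{remark}
Lin, Oguiso and Zhang computed $\plov$ on tori and asked whether tori realize all its values \cite[Theorem~1.4 and Question~1.5(2)]{LOZ25}. Corollary~\ref{cor:values}(1) answers this for projective varieties. The answer was known for surfaces \cite{AVdB90}, threefolds \cite{LOZ25} and fourfolds \cite{HJ26a}. General bounds go back to Keeler \cite{Kee00}. The best previous constraints were the parity $\plov(f)\equiv d\pmod2$ of \cite{LOZ25}, the bounds
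\[
d+\kappa(\kappa-1)\le\plov(f)\le\kappa d
\]
of Hu and Jiang \cite{HJ25,HJ26a}, and their theorem that, for $d\ge4$, no value lies strictly between $d(d-2)+2\lfloor d/4\rfloor$ and $d^2$. They conjectured that this gap starts at $(d-1)^2+1$. In characteristic zero this is the topmost gap given by Corollary~\ref{cor:values}(1). The results of \cite{HJ25,HJ26a} also hold in positive characteristic, and those of \cite{LOZ25} on compact K\"ahler manifolds. We do not treat these two settings.
\end{remark}

\subsection{Twisted systems}

Suppose that $f$ preserves a fibration and moves its base. Then $f$ acts on the generic fibre only semilinearly. An induction on the dimension must therefore deal with the following objects.

\begin{definition}\label{def:twisted}
A \emph{twisted system} $(F,f)$ consists of a smooth projective variety $F$ with $H^1(F,\cO_F)=0$, over a field abstractly isomorphic to $\bC$, and a scheme automorphism $f$ of $F$ covering an automorphism of that field, such that $f^*$ is quasi-unipotent on $\N^1(F)_\bR$.

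An \emph{invariant family} is an irreducible closed subvariety of the Chow variety of $F$ which is stable under a power of $f$ and whose general member $V$ is integral. It is \emph{covering} if $0<\dim V<\dim F$ and its members cover $F$. The system is \emph{primitive} if no covering invariant family has only finitely many members through a general point.
\end{definition}

\begin{theorem}[Quadratic growth]\label{thm:twisted}
Let $(F,f)$ be a primitive twisted system and let $H$ be ample on $F$. Then either $(f^n)^*H\cdot H^{\dim F-1}$ is bounded, or it grows like $n^2$ and $F$ contains a periodic prime divisor.
\end{theorem}

\begin{remark}
The model for the second case is a discrete Painlev\'e equation acting on Sakai's surfaces \cite{Sak01}. There the periodic divisor is anticanonical, and it does not move in a pencil. So one cannot expect to reduce Theorem~\ref{thm:main} to abelian varieties by invariant fibrations alone.
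\end{remark}

\begin{remark}
Our proofs use the existence of minimal models for generalized klt pairs, through Theorem~\ref{thm:mmp}(2). In arbitrary dimension this is a result of the recent preprint \cite{Ope26b}. It also follows from \cite[Theorem~B]{TX} and the minimal model theorem of \cite{Ope26a,LA26}. It enters only in the last step of the proof of Theorem~\ref{thm:twisted}.
\end{remark}

\subsection{Proof strategy}

Section~\ref{sec:levels} constructs the levels and proves $r_0\ge r_1$.

Section~\ref{sec:jets} shows that, on a primitive twisted system, a divisor which is very small compared with a suitable big class is equivalent to a combination of periodic divisors. We use a projective bundle over $F\times F$ and a jet determinant that vanishes along the diagonal. This device comes from OpenAI's proof of nonvanishing \cite[Sections~7--8]{Ope26a}; see \cite{LA26} for a treatment without Frobenius. We need it for divisors that are not pseudo-effective and for varieties that may be uniruled, so we give a full proof.

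Section~\ref{sec:quadratic} applies this to the top two coefficients of the polynomial $t\mapsto(f^t)^*H$. If the growth is faster than quadratic, the Tur\'an estimate of Hu and Jiang \cite{HJ26b} makes the second coefficient small. It is then invariant, which is impossible.

Section~\ref{sec:proofs} shows that, up to finite covers, $f$ is an affine map of a family of abelian varieties or has a fibration with primitive fibres. In the first case we compute the levels. In the second we compare them with the levels of the base or of a periodic divisor.

\section{Levels of a zero-entropy automorphism}\label{sec:levels}

We write $A\le B$ if $B-A$ is pseudo-effective. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided inequalities up to positive constants, for classes as well as for numbers. Intersection numbers of nef classes are monotone for $\le$. A class is \emph{invariant} if $f^*$ fixes it.

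We freely replace $f$ by an iterate, and so assume that $f^*=e^N$ with $N$ nilpotent. Put $H_t=e^{tN}H$. As in \cite{HJ26a}, consider the polynomial
\[
\Phi(t_1,\dots,t_d)\coloneqq H_{t_1}\cdots H_{t_d}.
\]
It is symmetric, positive on $\bZ^d$, and killed by $\sum_i\partial/\partial t_i$.

\begin{lemma}\label{lem:levels}
There are integers $\ell_1\ge\dots\ge\ell_d=0$ satisfying \eqref{eq:levels}. The degree of $\Phi$ in any $a$ of its variables is $2v_a$, where $v_a=\ell_1+\dots+\ell_a$. Uniformly in $n,\lambda\ge1$,
\begin{equation}\label{eq:product}
(L_n+\lambda H)^d\asymp\prod_{a=1}^d(n^{2\ell_a}+\lambda).
\end{equation}
The levels do not depend on $H$. They are unchanged by iteration and by equivariant generically finite surjective morphisms.
\end{lemma}

\begin{proof}
Substitute integers for the last $d-a$ variables. Any two ample classes are comparable, so the resulting polynomials are comparable on $\bZ^a$ and have the same degree. This is the degree of $\Phi$ in its first $a$ variables. By positivity it is an even number $2v_a$, and the top homogeneous part of $\Phi(t_1,\dots,t_a,0,\dots,0)$ is nonnegative. A Riemann sum gives $L_n^aH^{d-a}\asymp n^{2v_a}$.

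The Khovanskii--Teissier inequalities make $(v_a)$ concave, and translation invariance of $\Phi$ gives $v_d=v_{d-1}$. Put $\ell_a=v_a-v_{a-1}$. Expanding both sides gives \eqref{eq:product}. The last assertions hold because any two nef and big classes are comparable.
\end{proof}

\begin{lemma}\label{lem:bottom}
One has $r_0\ge r_1$.
\end{lemma}

\begin{proof}
Put $e=r_0+r_1$ and $a=d-e$, and define
\[
\Psi(t_{a+1},\dots,t_d)\coloneqq\lim_{m\to\infty}m^{-2v_a}\,L_m^a\cdot H_{t_{a+1}}\cdots H_{t_d}.
\]
This is the integral over $[0,1]^a$ of the part of $\Phi$ of top degree in $t_1,\dots,t_a$. Hence $\Psi$ is killed by $\partial=\sum_{i>a}\partial/\partial t_i$, and its degree in each variable is at most $2\ell_{a+1}\le2$.

The reverse Khovanskii--Teissier inequality \cite{JL23} says that
\[
(B^d)(A^aC^{d-a})\le\tbinom da(A^aB^{d-a})(B^aC^{d-a})
\]
for nef $A,B,C$. Take $(A,B,C)=(L_m,L_n,H)$ and let $m\to\infty$. The average of $\Psi$ over $\{0,\dots,n-1\}^e$ is then $\gtrsim n^{2v_d-2v_a}=n^{2r_1}$. So $\deg\Psi\ge2r_1$.

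The polynomials of degree at most two in each of $e$ variables form the $e$-th tensor power of the three-dimensional representation of $\mathfrak{sl}_2$, with lowering operator $\partial$. Those of degree greater than $e$ have positive weight, so $\partial$ is injective on them; compare \cite{HJ25}. Thus $2r_1\le e$.
\end{proof}

\section{Jet estimates on twisted systems}\label{sec:jets}

In this section and the next, $(F,f)$ is a primitive twisted system of dimension $d$ with $f^*=e^N$ and $N\ne0$. Pullback by $f$ preserves intersection numbers, dimensions of spaces of sections, and the canonical class. Since $H^1(F,\cO_F)=0$, numerical and $\bQ$-linear equivalence agree on $F$.

\subsection{Invariant families}

Taking images, fibres, intersections or irreducible components of the members of an invariant family produces finitely many families permuted by a power of $f$. Each of these is again invariant. We use this without further comment.

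The proof of part (3) below is the jet argument of Campana and Fujiki, which Pillay and Ziegler \cite{PZ03} carried over to difference fields. See \cite{CH08} for the related dichotomy in model theory.

\begin{lemma}\label{lem:simple}
\begin{enumerate}
\item No invariant class is big, and no invariant $\bQ$-divisor class has positive Iitaka dimension.
\item There are only finitely many periodic prime divisors.
\item There is no covering invariant family. In particular, an invariant family of prime divisors consists of a single periodic divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $A$ is big and invariant, then $H\lesssim A$ gives $H_t\lesssim A$ for all $t\in\bZ$ and every ample $H$. This forces $N=0$. If $A$ has Iitaka dimension strictly between $0$ and $d$, the fibres of its Iitaka fibration contradict primitivity.

(2) By (1), applied to iterates, these divisors are linearly independent in $\N^1(F)_\bQ$.

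(3) Otherwise choose a covering invariant family $\{V_c\}_{c\in\cT}$ whose members have maximal dimension $v<d$. For general $y\in F$, let $\cT_y$ parametrize the members through $y$. It has pure dimension, which is positive by primitivity. Each component of $\cT_y$ sweeps out a subvariety of dimension greater than $v$. By maximality this subvariety is $F$. Hence $\dim\cT_y+v=d+e$ with $e\ge0$, and $\dim\cT_y\ge e+1$.

For $j$ large, a general member through $y$ is determined by its $j$-jet at $y$. This gives a generically injective rational map $\iota$ from $\cT_y$ to a Grassmannian $G_y$ of quotients of $\cO_{F,y}/\mathfrak m_y^{j+1}$. Let $\xi$ be the Pl\"ucker class, and let $\Gamma_y\subset G_y\times F$ be the closure of $\{(\iota(c),y'):y'\in V_c\}$. The divisor class
\[
A\coloneqq\mathrm{pr}_{F*}(\xi^{e+1}\cap[\Gamma_y])
\]
does not depend on the general point $y$. It is invariant, because $f$ carries $(\Gamma_y,\xi)$ to $(\Gamma_{f(y)},\xi)$.

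A general linear space of codimension $e+1$ meets $\iota(\cT_y)$. A general such space through a general point of $\Gamma_y$ meets the $e$-dimensional fibre of $\Gamma_y\to F$ through that point in a finite set. Therefore general linear sections give nonzero effective divisors of class $A$ whose union is dense in $F$. This contradicts (1).
\end{proof}

Let $\cE$ be the sum of the periodic prime divisors. After iteration, each of them is invariant.

\subsection{Width and invariant fibrations}

Let $\cL$ be a big divisor on a smooth projective variety $Z$ of dimension $e$. Its \emph{width} $w(\cL)$ is the supremum of $\ord_z(\sigma)/m$ over all nonzero $\sigma\in H^0(m\cL)$, where $z$ is very general. Equivalently, it is the pseudo-effective threshold of the exceptional divisor over $z$. Thus $w$ is homogeneous and monotone for $\le$. A count of conditions gives $w(\cL)\ge\vol(\cL)^{1/e}$.

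The next lemma is an equivariant form of a known consequence of the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL95}; compare \cite{HK03,AI20}. We regard sections as rational functions.

\begin{lemma}\label{lem:gap}
Let $g$ be a semilinear birational self-map of $Z$ and let $C\ge1$ be an integer. Assume that for every sufficiently divisible $m$ there is a rational function $h_m\ne0$ with
\[
h_m\cdot g^*H^0(m\cL)\subset H^0(Cm\cL).
\]
If $w(\cL)>(2C)^e\vol(\cL)^{1/e}$, then $Z$ has a rational fibration, with fibres $W$ of dimension strictly between $0$ and $e$, such that:
\begin{enumerate}
\item the fibration is preserved by $g$ and by every automorphism of $Z$ preserving $\cL$;
\item for some $t>\vol(\cL)^{1/e}$ and for very general $W$, a nonzero section of some $m\cL$ vanishes to order at least $mt$ along $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For very general $z$ and $0<t<w(\cL)$, let $\Bs_z(t)\subsetneq Z$ be the common zero set of all $\sigma\in H^0(m\cL)$, $m\ge1$, with $\ord_z\sigma\ge mt$. If $z$ is isolated in $\Bs_z(t)$, then intersecting $e$ general such sections gives $t^e\le\vol(\cL)$. So the dimension of $\Bs_z(t)$ at $z$ lies in $[1,e-1]$ for each of the $e$ values
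\[
t=2(2C)^i\vol(\cL)^{1/e},\qquad 0\le i<e.
\]
Hence we may fix $t>\vol(\cL)^{1/e}$ such that this dimension has a constant value $\delta$ on $[t,2Ct]$, and $2Ct<w(\cL)$.

We recall the differentiation lemma: if $W\ni z$ is a component of $\Bs_z(t')$, then
\begin{equation}\label{eq:diff}
\ord_z\sigma\ge2mt'\quad\Longrightarrow\quad\ord_W\sigma\ge mt'.
\end{equation}
Indeed, let $\sigma$ and $W$ vary with $z$ over an \'etale neighbourhood. A derivative of $\sigma$ of order at most $mt'$ in the parameter $z$ still has order at least $mt'$ at $z$, so it vanishes on $W$. The total space of the $W$ dominates $Z$. By generic smoothness, derivatives in the parameter detect the multiplicity along this total space. This proves \eqref{eq:diff}.

Let $W$ be a $\delta$-dimensional component of $\Bs_z(Ct)$ through $z$. It is also a component of $\Bs_z(2Ct)$. A very general point $z'\in W$ is very general in $Z$, and \eqref{eq:diff} gives $\Bs_{z'}(Ct)\subset\Bs_z(2Ct)$. Near $z'$ the right-hand side equals $W$. So $\Bs_{z'}(Ct)$ has a unique $\delta$-dimensional component $W_{z'}$ through $z'$, and $W_{z'}=W$. The $W_z$ are therefore the fibres of a rational fibration, and $W_z\subset\Bs_z(t)$.

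The hypothesis on $g$ shows that $g$ maps the germ of $\Bs_z(t)$ at $z$ into $\Bs_{g(z)}(Ct)$. Hence $g(W_z)=W_{g(z)}$. The rest of (1) is clear, and (2) follows from \eqref{eq:diff}.
\end{proof}

\subsection{Symmetric differentials}

\begin{lemma}\label{lem:cotangent}
Let $A$ be a nef $\bQ$-divisor such that $K^+\coloneqq K_F+A$ is pseudo-effective. Let $B$ be a big divisor, let $i\ge0$, and put $u=w(B+iK^+)$.
\begin{enumerate}
\item At a very general point $x$, every nonzero section of $\Omega_F^{\otimes i}(B)$ vanishes to order at most $u+(d-1)i$.
\item $h^0\bigl((\Sym^i\Omega_F)(B)\bigr)\le(i+1)^{d-1}(u+1)(u+di+1)^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that a subsheaf $\mathcal G\subset\Omega_F^{\otimes i}$ of rank $\rho$ satisfies
\begin{equation}\label{eq:CP}
c_1(\mathcal G)\le\rho\,iK^+.
\end{equation}
By a limit argument we may assume that $A$ is ample. Represent it by a small multiple of a smooth divisor. Campana and P\u aun \cite[Theorem~1.3]{CP19} prove that, since $K_F+A$ is pseudo-effective, every quotient of the orbifold cotangent bundle of $(F,A)$ has nonnegative degree on every movable curve class $\alpha$. That bundle contains the pullback of $\Omega_F$ and has determinant the pullback of $K^+$. Hence $\mu_{\alpha,\max}(\Omega_F)\le K^+\cdot\alpha$. Maximal slopes add under tensor products \cite{GKP16}, and the movable cone of curves is dual to the pseudo-effective cone \cite{BDPP13}. This gives \eqref{eq:CP}, on any smooth projective variety.

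(1) Let $b\colon\widetilde F\to F$ be the blow-up of $x$, with exceptional divisor $G$. A section of order $o$ gives $\cO(oG-b^*B)\subset\Omega_{\widetilde F}^{\otimes i}$. By \eqref{eq:CP} on $\widetilde F$, the class $b^*(B+iK^+)-(o-(d-1)i)G$ is pseudo-effective.

(2) Let $S_j$ be the space of sections of order at least $j$ at $x$, and let $\rho_j$ be the rank of the sheaf that it generates. The initial forms in $S_j/S_{j+1}$ are vectors of homogeneous polynomials of degree $j$. They span a space of dimension at most $\rho_j$ over the field of rational functions. Projecting to $\rho_j$ suitable coordinates gives
\[
\dim S_j/S_{j+1}\le\rho_j(j+1)^{d-1}.
\]
Choose $\rho_0$ generically independent sections, $\rho_j$ of which lie in $S_j$ for each $j$. The sheaf generated by $S_0$ does not depend on $x$ and is a subbundle near $x$. The wedge product of the chosen sections is a nonzero section of its determinant, of order at least $\sum_{j\ge1}\rho_j$ at $x$. By \eqref{eq:CP}, this sum is at most $\rho_0u$. Finally, $\rho_0\le(i+1)^{d-1}$, and $S_j=0$ for $j>u+di$ by (1).
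\end{proof}

\subsection{Small divisors}

\begin{proposition}\label{prop:small}
Let $K^+$ be as in Lemma~\ref{lem:cotangent}. Let $D$ be a divisor with $f^*D\sim D+\Xi$, where $\Xi$ is supported on $\cE$. Suppose that there are big divisors $B_s$, $s\in\bZ_{>0}$, such that, as $s\to\infty$,
\[
f^*B_s,\ \ sK^+,\ \ s\cE,\ \ \pm sD\ \lesssim\ B_s,
\qquad
\vol(B_s)=o(s^d).
\]
Then $D$ is $\bQ$-linearly equivalent to a $\bQ$-divisor supported on $\cE$.
\end{proposition}

\begin{proof}
Implied constants do not depend on $s$. Write $B=B_s$. After replacing $B$ by a fixed multiple, we have $sK^+\le B$ and $\pm2sD\le B$. By primitivity and Lemma~\ref{lem:gap},
\[
w\coloneqq w(B)\asymp\vol(B)^{1/d},\qquad\text{so}\qquad\theta\coloneqq s/w\longrightarrow\infty.
\]

Subscripts $1,2$ denote pullbacks to $F\times F$. Let $Z=\mathbf P(\cO\oplus\cO(D_1-D_2))$, with its two sections $Z_0,Z_\infty$. Their complement $Z^\circ$ is a $\Gm$-torsor over $F\times F$. Let $\zeta$ be a rational fibre coordinate whose divisor on $Z^\circ$ is $D_1-D_2$. Put $\cL=B_1+B_2+s(Z_0+Z_\infty)$. Then
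\[
U_m\coloneqq H^0(Z,m\cL)=\bigoplus_{|a|\le ms}H^0(mB+aD)\otimes H^0(mB-aD)\,\zeta^a.
\]
All the divisors $mB\pm aD$ lie between $mB/2$ and $2mB$. Hence
\begin{equation}\label{eq:volL}
\vol(\cL)\asymp sw^{2d}=\theta w^{2d+1}.
\end{equation}

\smallskip
\emph{Step 1: vanishing along the diagonal.}
The torsor is trivial over the diagonal, so it has a section $\Delta\simeq F$ there. The conormal bundle of $\Delta$ in $Z^\circ$ is an extension of $\cO_F$ by $\Omega_F$, and $\cL|_\Delta=2B$. Put $\tau=cw\theta^{1/(2d)}$, where $c>0$ is a constant, and put $T=\lfloor m\tau\rfloor$. For large $s$ we have $w\le\tau\le s$. For $i<T$ it follows that $w(2mB+iK^+)\le3mw$.

Take $m$ large in terms of $s$. By Lemma~\ref{lem:cotangent}(2), vanishing to order $T$ along $\Delta$ imposes at most
\[
T\sum_{i<T}h^0\bigl((\Sym^i\Omega_F)(2mB)\bigr)\lesssim(m\tau)^{2d}\,mw=c^{2d}\,\theta\,(mw)^{2d+1}
\]
conditions on $U_m$. The implied constant does not depend on $c$. By \eqref{eq:volL}, we can fix $c$ so that this number is at most $n/2$, where $n=\dim U_m$.

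\smallskip
\emph{Step 2: the jet determinant.}
Let $\omega\le m\,w(\cL)$ be the largest order of a nonzero element of $U_m$ at a very general point. The evaluation map from $U_m\otimes\cO_{Z^\circ}$ to the jet bundle $J^\omega(m\cL)$ is generically injective. Its top exterior power is a nonzero section of $\bigwedge^nJ^\omega(m\cL)$. By Step~1, it vanishes to order at least $n(T-\omega)/2$ along $\Delta$.

The weights $a$ and $-a$ have the same multiplicity in $U_m$, so this section is $\Gm$-invariant. It descends to $F\times F$ together with the bundle. Restrict it to $F\times\{y\}$, with $y$ very general. There the descended cotangent bundle of $Z^\circ$ is an iterated extension of $\Omega_F$ and trivial bundles. So the descended bundle $\bigwedge^nJ^\omega(m\cL)$ has a filtration whose quotients are direct summands of bundles $\Omega_F^{\otimes i}(nmB)$ with $i\le n\omega$.

Apply Lemma~\ref{lem:cotangent}(1) at $y$ to the first nonzero graded component of the section. Since $w(nmB+iK^+)\le nmw+i$, we get
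\[
\tfrac12n(T-\omega)\le nmw+dn\omega.
\]
As $\tau/w\to\infty$, this gives $w(\cL)\gtrsim w\theta^{1/(2d)}$. By \eqref{eq:volL},
\begin{equation}\label{eq:unbalanced}
w(\cL)/\vol(\cL)^{1/(2d+1)}\longrightarrow\infty.
\end{equation}

\smallskip
\emph{Step 3: a fibration of $F\times F$.}
Write $f^*D=D+\Xi+\dv h$. Lift $f\times f$ to a birational map $g$ of $Z$ by $g^*\zeta=\zeta h_1/h_2$. If $\sigma\in H^0(mB+aD)$, then $h^af^*\sigma\in H^0(mf^*B+aD+a\Xi)$. Let $|\Xi|$ be obtained from $\Xi$ by taking absolute values of the coefficients. The divisor $CB-f^*B-s|\Xi|$ is big for some integer $C$ independent of $s$. So $g$ satisfies the hypothesis of Lemma~\ref{lem:gap} with this $C$.

Fix $s$ large. By \eqref{eq:unbalanced}, the lemma gives a fibration of $Z$ preserved by $g$ and by $\Gm$. By \eqref{eq:volL}, the number $t$ in the lemma exceeds $4w$.

A very general fibre $W$ does not contain the $\Gm$-orbit of its very general point. Otherwise every weight component of the section in Lemma~\ref{lem:gap}(2) would have order at least $mt$ at a very general point of $F\times F$. But a nonzero element of $H^0(mB+aD)\otimes H^0(mB-aD)$ has order at most $4mw$ there.

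Thus $W$ is generically finite over its image $W'\subset F\times F$, and $\dim W'>0$. By $\Gm$-invariance, the $W'$ are the fibres of a rational map $\psi\colon F\times F\dashrightarrow Q$. We take $Q$ to be the closure of this family in the Chow variety; it may be a point. Then $f\times f$ acts biregularly on $Q$, and $\psi$ is equivariant.

\smallskip
\emph{Step 4: $W'$ is not generically finite over its images in both factors.}
Suppose that it is. By Lemma~\ref{lem:simple}(3), both images are $F$. As $H^1(F,\cO_F)=0$, the pullback by $\psi$ of a hyperplane section of $Q$ has class $A_1+A'_2$, where $A,A'$ are divisors on $F$. Both are big, because $\psi$ is generically finite on general slices $F\times\{y\}$ and $\{x\}\times F$.

A hyperplane that misses the point $[W']$ pulls back to a divisor meeting $W'$ only in the indeterminacy locus $\Sigma$ of $\psi$. Let $p_1,p_2$ be the projections from a resolution of $W'$. Then $p_1^*A+p_2^*A'\sim G$ for an effective divisor $G$ lying over $W'\cap\Sigma$. The divisor $p_{1*}G$ is big. Since $\Sigma$ is invariant, the divisorial components of $p_1(W'\cap\Sigma)$ form invariant families. By Lemma~\ref{lem:simple}(3), they lie in $\cE$. So $\cE$ is big, contrary to Lemma~\ref{lem:simple}(1).

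\smallskip
\emph{Step 5: conclusion.}
By Step~4 and symmetry, we may assume that the second projection of $W'$ has fibres of positive dimension. By Lemma~\ref{lem:simple}(3), these fibres are all of $F$. So for general $y$, the slice $F\times\{y\}$ lies in one $W'$. A fibre $W$ above $W'$ restricts to a rational multisection of $Z^\circ$ over this slice, of some degree $b\ge1$. It is unique up to $\Gm$.

Let $\zeta_y$ be the norm of $\zeta$ along this multisection. It is a rational function on $F$, well defined up to a scalar. Put $\Xi_y=\dv\zeta_y-bD$. Invariance under $g$ shows that $f^*\zeta_{f(y)}$ is a scalar multiple of $h^b\zeta_y$. Hence
\[
f^*\Xi_{f(y)}=\Xi_y-b\,\Xi.
\]
The components of $\Xi_y$ outside $\cE$ therefore form invariant families. By Lemma~\ref{lem:simple}(3), there are no such components. Thus $bD\sim-\Xi_y$ is supported on $\cE$.
\end{proof}

\section{From jet estimates to quadratic growth}\label{sec:quadratic}

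\subsection{Two inputs}

The first is a consequence of the Lorentzian Ptolemy inequality.

\begin{theorem}[{Hu--Jiang \cite[Theorem~4.1]{HJ26b}}]\label{thm:turan}
Let $\mathcal C$ be a nonempty open convex cone in a finite-dimensional real vector space, and let $Q$ be a symmetric $e$-linear form, $e\ge2$. Assume that $Q$ is positive on $\mathcal C^e$ and that $Q(-,-,h_3,\dots,h_e)$ has at most one positive eigenvalue for all $h_i\in\mathcal C$. Let $N$ be a nilpotent operator such that $\exp N$ preserves $Q$ and $\mathcal C$. For $h\in\mathcal C$, let $\mu_i$ be the degree in $t$ of $Q$ evaluated on $i$ copies of $\exp(tN)h$ and $e-i$ copies of $h$. Then
\[
2\mu_i-\mu_{i-1}-\mu_{i+1}\le4\qquad(0<i<e).
\]
\end{theorem}

The second is the form of the minimal model theorem that we need.

\begin{theorem}[\cite{Ope26b,TX}]\label{thm:mmp}
Let $(F,\Gamma)$ be a klt $\bQ$-pair with $F$ smooth projective of dimension $d$. Let $M$ be a nef Cartier divisor, let $t>2d$ be an integer, and put $J=K_F+\Gamma+tM$.
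\begin{enumerate}
\item If $J$ is not pseudo-effective, then $F$ is covered by curves of $M$-degree zero.
\item If $J$ is pseudo-effective, there are birational morphisms $p\colon\widetilde F\to F$ and $p'\colon\widetilde F\to F'$ of normal projective varieties, and nef $\bQ$-Cartier divisors $J',M'$ on $F'$, such that
\[
p^*M=p'^*M',\qquad p^*J=p'^*J'+E,
\]
with $E$ effective and $p'$-exceptional.
\end{enumerate}
\end{theorem}

\begin{proof}
Regard $tM$ as the nef part of a generalized pair. If $J$ is pseudo-effective, this pair has a minimal model by \cite{Ope26b}. By \cite[Theorem~A]{TX}, some $J$-MMP terminates, with a Mori fibre space in case (1) and with a minimal model in case (2).

A $J$-negative extremal ray is $(K_F+\Gamma)$-negative. So it contains a curve of $-(K_F+\Gamma)$-degree at most $2d$. Since $t>2d$, the divisor $M$ has degree zero on the ray and descends to a nef Cartier divisor. The same holds at every step, including the final contraction in case (1). Both assertions follow.
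\end{proof}

\subsection{Proof of Theorem~\ref{thm:twisted}}

If $N=0$, the degrees are bounded. So assume that $N\ne0$, and let $k$ be the degree of $t\mapsto H_t$. Since $H_t$ is ample for all $t\in\bZ$, the integer $k$ is even and $M\coloneqq N^kH$ is nef, nonzero and invariant. Every class lies between two multiples of $H$, so $N^{k+1}=0$ and $k\ge2$. Rescale $H$ so that $M$ is Cartier.

Put $A=(2d+1)M$. We claim that $K^+=K_F+A$ is pseudo-effective. Otherwise $F$ is covered by $M$-trivial curves, by Theorem~\ref{thm:mmp}(1). Consider the nef reduction of $M$ \cite{BCE02}. This is the unique almost holomorphic fibration such that $M$ is numerically trivial on general fibres and positive on every uncontracted curve through a very general point. It is preserved by $f$. Its fibres have positive dimension, and they are proper subvarieties because $M\ne0$. This contradicts primitivity.

Choose a rational $\epsilon>0$ such that $(F,\epsilon\cE)$ is klt. Let $J$ be a Cartier multiple of $K_F+\epsilon\cE+2A$. It is invariant, hence not big, and
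\[
K^+,\ \cE,\ M\ \lesssim\ J.
\]
By continuity of the volume, $\vol(H+sJ)=o(s^d)$. Apply Proposition~\ref{prop:small} with $B_s=H+sJ$ and with $D$ a multiple of $M$. It shows that $M$ is equivalent to a $\bQ$-divisor supported on $\cE$. In particular, $\cE\ne0$.

It remains to show that $k=2$. Suppose that $k\ge4$, and put
\[
B_s\coloneqq H+sJ+s^2M.
\]
We claim that
\begin{equation}\label{eq:volB}
\vol(B_s)=O(s^{d-1}).
\end{equation}
Use Theorem~\ref{thm:mmp}(2) to write $p^*J=P+E$, with $P$ nef and pulled back from $F'$. We omit $p^*$ from the notation. Choose $H'$ ample on $F'$ with $H\le p'^*H'$. Since $E$ is exceptional and $M$ is pulled back from $F'$,
\[
\vol(B_s)\le(p'^*H'+sP+s^2M)^d\lesssim\sum_{a+b+c=d}s^{\,d-a+c}\;H^aP^bM^c.
\]
So it suffices to show that $H^aP^bM^c>0$ implies $c<a$.

As $P^d=\vol(J)=0$, we have $a+c\ge1$. We may thus assume that $c\ge1$. Consider the form
\[
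Q(D_1,\dots,D_{a+c})\coloneqq P^b\cdot D_1\cdots D_{a+c}
\]
on $\N^1(F)_\bR$. On every smooth model dominating $\widetilde F$, the class $P$ is the positive part of Nakayama's decomposition of the pullback of $J$ \cite[Chapter~III]{Nak04}. This positive part depends only on the class of $J$, which is invariant. Hence $f^*$ preserves $Q$.

Let $\mu_i$ be the degree in $t$ of $P^bH_t^iH^{a+c-i}=P^bH^iH_{-t}^{a+c-i}$. Then
\[
\mu_i\le k\min(i,a+c-i),\qquad\mu_c=kc.
\]
So $c\le a$. Suppose that $c=a$. The form $Q$ is positive on the ample cone, and by the Hodge index theorem it satisfies the hypotheses of Theorem~\ref{thm:turan}. But
\[
2\mu_a-\mu_{a-1}-\mu_{a+1}\ge2ka-2k(a-1)=2k\ge8,
\]
which contradicts that theorem. This proves \eqref{eq:volB}.

Now put $D=N^{k-1}H$. The classes
\[
s^{2-k}H_{\pm s}=\frac{s^2M}{k!}\pm\frac{sD}{(k-1)!}+O(1)
\]
are ample, so $\pm sD\lesssim H+s^2M\le B_s$. Moreover $f^*D\equiv D+M$, and $M$ is equivalent to a $\bQ$-divisor supported on $\cE$. Thus Proposition~\ref{prop:small} applies to a multiple of $D$. It shows that $D$ is a combination of invariant divisors. Then $M=ND=0$, a contradiction. \qed

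\section{Proofs of the main results}\label{sec:proofs}

\subsection{A dichotomy up to finite covers}

Let $f$ be a zero-entropy automorphism of a projective variety $X$. A \emph{cover} of $X$ is a finite extension of $\bC(X)$ to which a power of $f$ extends. Normalization and functorial resolution give it a smooth projective model on which this power is an automorphism. By Lemma~\ref{lem:levels}, the levels are unchanged.

Call a subfield $\bC\subset\K\subset\bC(X)$ \emph{stable} if it is algebraically closed in $\bC(X)$ and a power of $f$ maps it onto itself. After a modification of $X$, such a field is realized by an equivariant morphism $\pi\colon X\to Y$ of smooth projective varieties, where $f$ acts on $Y$ as a zero-entropy automorphism. To see this, take the closure of the family of fibres in the Chow variety, and resolve it and the graph functorially.

\begin{proposition}\label{prop:dichotomy}
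After passing to a cover and an iterate, one of the following holds.
\begin{enumerate}
\item[(A)] There are a field $\K_0$ of invariant functions, an abelian variety $A$ over $\K_0$ with an automorphism $x\mapsto\varphi(x)+b$, and an equivariant, dominant, generically finite rational map $X\dashrightarrow A$ over $\K_0$.
\item[(B)] There is an equivariant fibration $\pi\colon X\to Y$ whose geometric generic fibre is a primitive twisted system of positive dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\K_0$ be the field of periodic rational functions. It is stable and finitely generated, so we may assume that $f$ fixes it pointwise. Consider the Albanese map of $X$ over $\K_0$, with values in the Albanese torsor. Let $\K_1\subset\bC(X)$ be the relative algebraic closure of the function field of its image. This field is stable. Pass to a cover for which its transcendence degree is maximal.

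Suppose that $\K_1=\bC(X)$. The quotient of the Albanese image by its stabilizer is of general type \cite[Theorem~10.9]{Uen75}, so $f$ has finite order on it. By the definition of $\K_0$, this quotient is a point. Hence the Albanese map is surjective and generically finite. A finite extension of $\K_0$ trivializes the torsor, and we are in case (A).

Otherwise, choose a cover and a stable field $\K_1\subset\K\subsetneq\bC(X)$ with $\K$ of maximal transcendence degree. Extend $f|_\K$ to an automorphism $\sigma$ of $\overline\K$, and let $F$ be the fibre over $\overline\K$. The degrees of the iterates of $f$ on $F$ grow polynomially, so $f^*$ is quasi-unipotent on $\N^1(F)_\bR$ by Kronecker's theorem.

We show that $H^1(F,\cO_F)=0$. If not, the Albanese variety $\mathcal A$ of the generic fibre is nonzero. It is isomorphic to its conjugate by $\sigma$, so $\sigma$ preserves $\K'=\K(\mathcal A[3])$. Choose a polarization and a level-$3$ structure. Up to automorphisms, an abelian variety has finitely many polarizations of a given degree \cite{NN81}. Hence the corresponding point of the fine moduli scheme has a finite orbit under $\sigma$. So $\mathcal A_{\K'}$ descends to an abelian variety $A$ over the field of periodic elements of $\K'$.

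Compose the relative Albanese map with a finite map from the Albanese torsor to $\mathcal A$. We obtain a rational map from the cover $\K'\cdot\bC(X)$ to $A$ which is nonconstant on $F$. Its coordinates are not all algebraic over $\K_1$. This contradicts the maximality of $\K_1$.

Thus $(F,f)$ is a twisted system. Suppose that it has a covering invariant family $\cT$ with finitely many members through a general point. The field of definition of $\cT$ is finite over $\K$ and preserved by a power of $\sigma$. The universal family is then a cover of $X$. The function field of $\cT$ gives a proper stable subfield of this cover, of larger transcendence degree than $\K$. This is impossible, so we are in case (B).
\end{proof}

\subsection{Families of abelian varieties}

\begin{proposition}\label{prop:abelian}
In case \textnormal{(A)}, one has $r_0\ge r_1\ge\cdots$.
\end{proposition}

\begin{proof}
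The degrees of $\varphi^n$ grow polynomially, so we may assume that $\varphi-1$ is nilpotent. Abelian varieties up to isogeny form a semisimple category, in which $\varphi-1$ has a Jordan form. After an isogeny, we thus have $A=\prod_{k\ge1}A_k^k$, with one block of size $k$ acting on $A_k^k$. Put $g_k=\dim A_k$.

Regard the coordinates as points of $A_k(\bC(X))$. Let $x_{k,0}$ be the coordinate generating the block, and put $x_{k,j}=(f^*-1)^jx_{k,0}$. The $x_{k,j}$ with $j<k$ are again coordinates, translated by points of $A_k(\K_0)$. The last one, $x_{k,k}$, lies in $A_k(\K_0)$.

Let $S$ be a projective model of $\K_0$, with ample divisor $H_S$. Choose a projective model of $A_k$ over $S$, with an ample divisor $\mathcal H$ that is symmetric on $A_k$. For $x\in A_k(\bC(X))$ form Tate's limit
\[
\hat h(x)\coloneqq\lim_{m\to\infty}4^{-m}(2^mx)^*\mathcal H.
\]
The terms are nef classes on birational models of $X$. Consecutive terms differ by a class between $-C4^{-m}H_S$ and $C4^{-m}H_S$. So intersection numbers of such limits are defined, nonnegative and monotone. By the theorem of the cube, $\hat h$ is a quadratic form with nef values. See \cite[Section~6.1]{YZ} for this construction.

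Since $X\dashrightarrow A$ is generically finite, $H\asymp H_S+\sum_k\sum_{i<k}\hat h(x_{k,i})$. We have $(f^t)^*x_{k,i}=\sum_{j\ge i}\binom t{j-i}x_{k,j}$. For large $n$, the real quadratic forms
\[
\frac1n\sum_{t<n}\sum_{i<k}\Bigl(\sum_{j=i}^k\tbinom t{j-i}\xi_j\Bigr)^2
\qquad\text{and}\qquad
\sum_{j=0}^kn^{2j}\xi_j^2
\]
are uniformly comparable; the terms with $i=0$ give the lower bound. Therefore
\[
L_n\asymp H_S+\sum_k\sum_{j=0}^kn^{2j}\,\hat h(x_{k,j}).
\]

Put $\beta_0=H_S$ and $\beta_k=\hat h(x_{k,k})$ for $k\ge1$. These are classes on $S$, and $\beta_k\lesssim H_S$. Consider a top intersection of classes from $S$ with the powers $\hat h(x_{k,j})^{a_{k,j}}$, $j<k$. Doubling the coordinate $x_{k,j}$ multiplies it by $4^{a_{k,j}}$, and also by the degree $4^{g_k}$. So it vanishes unless all $a_{k,j}=g_k$. In that case it is a fixed positive multiple of the intersection number on $S$. Hence, for $\lambda\ge1$,
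\begin{equation}\label{eq:abelian}
(L_n+\lambda H)^d\asymp\prod_{k}\prod_{j<k}(n^{2j}+\lambda)^{g_k}\cdot\Bigl(\sum_{k\ge0}(n^{2k}+\lambda)\beta_k\Bigr)^{\dim S}.
\end{equation}

The polynomial $(\sum y_k\beta_k)^{\dim S}$ is a limit of volume polynomials of nef classes. Its support is therefore the set of integral bases of a polymatroid \cite{BH20}. By the greedy algorithm, a single exponent $(c_k)$ in the support maximizes every linear form whose weights are nondecreasing in $k$. So the last factor in \eqref{eq:abelian} is comparable to $\prod_k(n^{2k}+\lambda)^{c_k}$. Comparison with \eqref{eq:product} gives
\[
r_j=c_j+\sum_{k>j}g_k.
\]

Finally, let $k\ge1$. For every integer $m$, the point $x_{k,0}+mx_{k,k}$ can replace $x_{k,0}$ as a coordinate. By the doubling argument, the $(g_k+1)$-st power of its height has zero intersection with powers of $H$. The same holds for $\beta_k=\lim_mm^{-2}\hat h(x_{k,0}+mx_{k,k})$. Hence $c_k\le g_k$, and $r_j\le\sum_{k\ge j}g_k\le r_{j-1}$ for $j\ge1$.
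\end{proof}

\subsection{The induction}

\begin{lemma}\label{lem:fibration}
Let $\pi\colon X\to Y$ be a surjective morphism of projective varieties, with ample divisors $H$ and $H_Y$.
\begin{enumerate}
\item There is $C>0$ such that $b+CH_Y$ is nef whenever $H+\pi^*b$ is nef.
\item Uniformly for nef classes $\Theta$ on $Y$ and $\lambda>0$,
\[
(\pi^*\Theta+\lambda H)^{\dim X}\asymp\lambda^{\dim X-\dim Y}(\Theta+\lambda H_Y)^{\dim Y}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to find, above each curve in $Y$, a curve on which $C\pi^*H_Y-H$ has nonnegative degree. For large $C$, this divisor is big on a fixed generically finite multisection. That handles all curves not contained in some proper closed subset of $Y$. Conclude by noetherian induction.

(2) For $i\le\dim Y$, we have $\pi^*\Theta^i\cdot H^{\dim X-i}\asymp\Theta^i\cdot H_Y^{\dim Y-i}$. One inequality follows from $\pi^*H_Y\lesssim H$. The other holds because the fixed effective cycle $\pi_*H^{\dim X-i}$ is part of a complete intersection of multiples of $H_Y$. Now expand.
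\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove that $r_0\ge r_1\ge\cdots$ by induction on $d$, the case of a point being empty. By Propositions~\ref{prop:dichotomy} and~\ref{prop:abelian}, we may assume that we are in case (B). Let $F$ be the geometric generic fibre of $\pi\colon X\to Y$.

Since $H^1(F,\cO_F)=0$, a rational class which is numerically trivial on $F$ is represented by a vertical $\bQ$-divisor. Only finitely many vertical prime divisors are not pullbacks from $Y$. After iteration, they are invariant. So such a class has the form
\begin{equation}\label{eq:vertical}
\pi^*b+E,\qquad E\text{ vertical},\quad NE=0.
\end{equation}

\smallskip
\emph{Case 1: the degrees on $F$ are bounded.}
Apply \eqref{eq:vertical} to $NH$. This gives $H_t=H+tE+\pi^*b_t$ for some classes $b_t$. As $H_t$ is ample for all $t\in\bZ$, the divisor $E$ has degree zero on every contracted curve. A vertical divisor with this property is a pullback from the smooth variety $Y$. Indeed, subtract a pullback to make it very exceptional, and apply the negativity lemma \cite[Lemma~3.3]{Bir12} to it and to its negative. So we may take $E=0$.

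By Lemma~\ref{lem:fibration}(1), $b_t+CH_Y$ is nef for all $t\in\bZ$. Since $b_t=-(f^t)^*b_{-t}$, we get $b_t\le C(f^t)^*H_Y$. Also $\pi^*(f^t)^*H_Y\lesssim H_t$. Let $L_n^Y$ be the analogue of $L_n$ on $Y$. Averaging gives
\[
L_n+\lambda H\asymp\pi^*L_n^Y+\lambda H\qquad(\lambda\ge1).
\]
By Lemma~\ref{lem:fibration}(2) and \eqref{eq:product}, the levels of $X$ are those of $Y$ together with $\dim F$ zeros. We conclude by induction.

\smallskip
\emph{Case 2: the degrees on $F$ are unbounded.}
By Theorem~\ref{thm:twisted}, the class $N^3H$ is numerically trivial on $F$. The same theorem gives, after iteration, an invariant prime divisor $V\subset X$ that dominates $Y$.

By \eqref{eq:vertical}, $N^jH$ is a pullback from $Y$ for all $j\ge4$. Hence $L_n$ differs from a pullback by $O(n^3)$. By Lemma~\ref{lem:fibration}(1), there are nef classes $\Theta_n$ on $Y$ with
\[
L_n=\pi^*\Theta_n+O(n^3)\quad\text{in }\N^1(X)_\bR.
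\]
So $L_n+\lambda H\asymp\pi^*\Theta_n+\lambda H$ for $\lambda\ge n^3$, both on $X$ and after restriction to $V$. Apply Lemma~\ref{lem:fibration}(2) to $X\to Y$ and to $V\to Y$. With \eqref{eq:product}, this gives
\[
\prod_{j\ge0}(n^{2j}+\lambda)^{r_j(X)}\asymp\lambda\prod_{j\ge0}(n^{2j}+\lambda)^{r_j(V)}\qquad(\lambda\ge n^3).
\]
Take $\lambda=n^x$ and compare the exponents as functions of $x\ge3$. It follows that $r_j(X)=r_j(V)$ for all $j\ge2$.

Next, $L_n^{d-1}\cdot V\lesssim L_n^{d-1}\cdot H$. So $\sum jr_j(V)\le\sum jr_j(X)$, and hence $r_1(V)\le r_1(X)$. By Lemma~\ref{lem:bottom} and the induction hypothesis for $V$,
\[
r_0(X)\ge r_1(X)\ge r_1(V)\ge r_2(X)\ge r_3(X)\ge\cdots.
\]
This completes the induction.

\smallskip
Let $(k_i)$ be the conjugate partition, so that $r_j=\#\{i:k_i>j\}$. By \eqref{eq:levels},
\[
\plov(f)=d+2\sum_a\ell_a=\sum_j(2j+1)r_j=\sum_i\sum_{j<k_i}(2j+1)=\sum_ik_i^2.
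\]
Finally $k_1=\ell_1+1$, and $H_t\cdot H^{d-1}$ has degree $2\ell_1$ by Lemma~\ref{lem:levels}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
A unipotent matrix in $\mathrm{GL}_d(\bZ)$ with Jordan blocks of sizes $k_i$ acts on $E^d$ with $\plov=\sum k_i^2$ \cite[Theorem~1.4]{LOZ25}. Together with Theorem~\ref{thm:main}, this proves (1). The Gelfand--Kirillov dimension of $B(X,f,L)$ is $\plov(f)+1$ by \cite{Kee00} and \cite[Theorem~1.7]{LOZ25}, which gives (2). Among partitions of $d$ with largest part $\kappa$, the sum of squares is largest for $(\kappa,\dots,\kappa,b)$, by convexity. The corresponding automorphism of $E^d$ attains it. This proves (3).
\end{proof}

\end{document}
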